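\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\x}{\times}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newcounter{cntNotation}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
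\newtheorem{notation}[cntNotation]{Notation}

\title{Non-conservation of dimension in finite-energy solutions of the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $h\in[1,3]$, we construct an energy-conserving weak solution of the incompressible Euler equations in $\RR^3$ whose vorticity is a finite measure, with compact support of Hausdorff dimension $1$ at the initial time and $h$ at all later times. The case $h=1$ gives vortex filaments that have finite energy and remain exactly one-dimensional. No smaller dimension is compatible with finite energy.

More generally, the dimension can be prescribed at every time, as any function into $[1,3]$ that is a lower limit of continuous functions. Solutions with a given dimension function are dense in $C_tL^2_x$ among all weak solutions in that space, and they emanate from every finite-energy datum with compactly supported vorticity.

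This answers, for weak solutions with the true Biot--Savart law, the question of dimension conservation that Fefferman, Pooley and Rodrigo studied for model kernels.
\end{abstract}

\section{Introduction}

An ideal incompressible fluid filling $\RR^3$ moves according to the Euler equations
\begin{equation}\label{eqEuler}
\p_tu+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0.
\end{equation}
For regular solutions these can be written in terms of the vorticity $\omega=\curl u$ as
\begin{equation}\label{eqVorticity}
\p_t\omega+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u,\qquad u=\curl(-\Delta)^{-1}\omega .
\end{equation}
As long as $u$ is Lipschitz, the support of $\omega$ is carried by a bi-Lipschitz flow and its Hausdorff dimension does not change. The classical models of vortex sheets and filaments presuppose the same for singular vorticities.

Fefferman, Pooley and Rodrigo \cite{FPR}, motivated by the filament problem, asked when this is justified. They showed that if the Biot--Savart kernel in \eqref{eqVorticity} is replaced by a specially designed continuous kernel, then there is a measure-valued solution in which a line segment opens into a two-dimensional ribbon. Here we treat the Euler equations themselves.

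The first difficulty is to find one-dimensional solutions at all. A non-zero vorticity on a smooth curve has infinite energy, so \eqref{eqEuler} has no distributional meaning for it. For this reason filaments are usually studied as limits of tubes of positive thickness. See \cite{Fraenkel,GJZ} for rings, \cite{DDMW} for helices, and Jerrard and Seis \cite{JerrardSeis} for a conditional derivation of the binormal flow. Flandoli and Gubinelli \cite{FlandoliGubinelli} used fractal cross-sections to give filaments finite energy in a statistical model, without an evolution.

Several constructions let a singular vorticity spread into a region of positive volume. Gancedo, Hidalgo-Torn\'e and Mengual \cite{GHM} start from a circular filament of infinite energy and obtain dissipative solutions with vorticity in a ring of thickness $\sqrt t$. For vortex sheets that open into a turbulent zone, see \cite{Szekelyhidi,MengualSzekelyhidi,EPP}. In the plane, Li \cite{Li} and Demmel and Wiedemann \cite{DemmelWiedemann} have recently constructed solutions for vortex sheet data of arbitrary sign; in \cite{DemmelWiedemann} the vorticity becomes an $L^1$ function at once. Grotto and Pappalettera \cite{GrottoPappalettera} showed that a point vortex can burst into three, which does not change the dimension. Wild solutions whose singular sets are small in \emph{time} appear in \cite{BCV,CheskidovLuo,DeRosaHaffter}. We do not know of an earlier non-zero finite-energy solution in $\RR^3$ whose vorticity stays on a set of dimension less than two.

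In this paper we construct such solutions, and we show that the dimension obeys no law of evolution, even if the energy is conserved. We now give precise statements. Throughout, $I\subset\RR$ is an interval of positive length.

\begin{definition}\label{defWeak}
A field $u\in C(I;L^2(\RR^3;\RR^3))$ is a \emph{weak solution} of \eqref{eqEuler} if $\dv u(t)=0$ for all $t$ and
\[
\int_I\int_{\RR^3}u\cdot\p_t\phi+u\otimes u:\nabla\phi\ \d x\,\d t=0
\]
for all divergence-free $\phi\in C_c^\infty(\operatorname{int}I\x\RR^3;\RR^3)$.
\end{definition}

We will control the dimension of the whole vorticity measure as well as that of its support.

\begin{definition}\label{defPure}
A non-zero finite vector-valued measure $\omega$ has \emph{pure dimension} $h$ if $\supp\omega$ is compact, $\dim_H\supp\omega=h$, and $|\omega|(A)=0$ for every Borel set $A$ with $\dim_HA<h$.

A \emph{dimension profile} on $I$ is a function $h:I\to[1,3]$ of the form $h=\liminf_kh_k$, with each $h_k$ continuous.
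\end{definition}

Every semicontinuous function into $[1,3]$ is a dimension profile. The examples to keep in mind are $h\equiv1$, and the function that equals $1$ at $t=0$ and a larger constant for $t>0$.

Our first result, proved in Subsection \ref{secFilaments}, produces filaments around a given moving curve.

\begin{theorem}\label{thmFilament}
Let $\gamma_t$, $t\in[0,T]$, be a smooth family of embedded, oriented, closed curves in $\RR^3$ such that
\begin{equation}\label{eqImpulses}
\oint_{\gamma_t}x\x\d x\quad\text{and}\quad\oint_{\gamma_t}|x|^2\,\d x\quad\text{are independent of }t.
\end{equation}
For every $\eps>0$ there exists $e_0>0$ with the following property. For any dimension profile $h$ and any continuous $e:[0,T]\to(e_0,\infty)$ there is a weak solution $u$ such that, for every $t\in[0,T]$:
\begin{enumerate}
\item $\omega(t)=\curl u(t)$ is a measure of pure dimension $h(t)$;
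\item $\|u(t)\|_{L^2}^2=e(t)$;
\item $\supp\omega(t)$ lies within distance $\eps$ of $\gamma_t$, and for all $\phi\in C_c^\infty(\RR^3;\RR^3)$,
\[
|\omega(t)|(\RR^3)\leq\operatorname{length}(\gamma_t)+\eps,\qquad
\Big|\langle\omega(t),\phi\rangle-\oint_{\gamma_t}\phi\cdot\d x\Big|\leq\eps\|\phi\|_{C^1}.
\]
\end{enumerate}
\end{theorem}

In particular the energy may be constant or strictly decreasing. Condition \eqref{eqImpulses} expresses the conservation of linear and angular impulse, and it is necessary. It holds for any knot at rest and for any smooth embedded solution of the binormal flow.

In Subsection \ref{secDensity} we see that solutions of any given dimension are abundant. With $h\equiv1$, the next theorem says that every weak solution, smooth or not, is a strong limit of exact solutions with one-dimensional vorticity.

\begin{theorem}\label{thmDensity}
Let $v$ be a weak solution on $[0,T]$, let $h$ be a dimension profile, and let $e$ be continuous with $e(t)>\|v(t)\|_{L^2}^2$. There is a weak solution $u$ such that, for every $t\in[0,T]$, $\curl u(t)$ has pure dimension $h(t)$ and
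\[
\|u(t)\|^2_{L^2}=e(t),\qquad\|u(t)-v(t)\|_{L^2}\leq3\left(e(t)-\|v(t)\|_{L^2}^2\right)^{1/2}.
\]
\end{theorem}

Finally, in Subsection \ref{secCauchy}, we turn to the initial value problem.

\begin{theorem}\label{thmCauchy}
\leavevmode
\begin{enumerate}
\item Let $u_0\in L^2$ be divergence free, with $\curl u_0$ a compactly supported distribution, and let $h$ be a dimension profile on $(0,\infty)$. There is a weak solution on $[0,\infty)$ with $u(0)=u_0$ whose vorticity has pure dimension $h(t)$ for all $t>0$.
\item For any $T>0$ there is a datum $u_0$, with vorticity of pure dimension $1$, such that for every dimension profile $h$ on $(0,T]$ there is a weak solution on $[0,T]$ with $u(0)=u_0$ that conserves energy and whose vorticity has pure dimension $h(t)$ for all $t>0$.
\end{enumerate}
\end{theorem}

The range $[1,3]$ is optimal. So is the integrability of $u$ when $h=1$. Both facts follow from a standard capacity argument, which we give in the Appendix.

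\begin{proposition}\label{propSharp}
Let $u\in L^2(\RR^3;\RR^3)$ be non-zero and divergence free, and suppose that $Z=\supp\curl u$ is compact. If $u\in L^p_{\mathrm{loc}}$ with $2\leq p<\infty$, then $\cH^{3-p/(p-1)}(Z)=\infty$. In particular $\dim_HZ\geq1$, and if $\dim_HZ=1$ then $u\notin L^p_{\mathrm{loc}}$ for any $p>2$.
\end{proposition}

Our solutions are harmonic potential flows off the support of the vorticity, but they solve \eqref{eqEuler} only in the sense of Definition \ref{defWeak}. We do not claim that they have a Lagrangian flow or satisfy a local energy inequality. When $h=1$, the cubic term in that inequality is not even locally integrable. The results do not address the vortex filament conjecture for smooth solutions.

The proof is a convex integration scheme in the tradition of De Lellis and Sz\'ekelyhidi \cite{DeLellisSzekelyhidi} and Buckmaster and Vicol \cite{BuckmasterVicol}. Its main obstacle is a circularity. To keep the support small, the error in the equation must be balanced by a stress inside a very thin set. The thinner and more complicated that set is, the larger the stress must be. But the usual way to reduce the error adds many oscillations, which make the set more complicated.

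In Section \ref{secBundles} we show how to gather vorticity into thin tubes while hardly changing the velocity, the error or the total variation. In Section \ref{secForces} we approximate the error by the forces of a truss whose bars end on those tubes or at finitely many nodes. We then cancel these forces with a small vortex that flies along the bars one at a time. At each instant the support therefore consists of a set fixed in advance and at most two moving points, up to arbitrarily small neighbourhoods, however accurate the cancellation is. This breaks the circularity in Section \ref{secIteration}.

The flying vortex is a variant of the intermittent jets and temporal correctors of Buckmaster, Colombo and Vicol \cite{BCV}. The idea of using one building block at a time and cancelling the error by time averages is due to Bru\`e, Colombo and Kumar \cite{BCK}; see \cite{NguyenWang} for moving vortices in three dimensions. The role of linear and angular momentum in localising a stress was made clear by Isett and Oh \cite{IsettOh}. The representation of forces by bars comes from the theory of Michell trusses \cite{BGS}. We adjust the energy with the steady flow of Gavrilov \cite{Gavrilov}, which is also a building block in \cite{EPP}.

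\section{Vorticities with fractal structure}\label{secBundles}

In this section we introduce the vorticities from which our approximate solutions are built. They are written in Clebsch variables, and are concentrated by composing those variables with staircase functions.

\subsection{Notation and a family of staircases}

\begin{notation}
Topological notions for subsets of $I$ and $I\x\RR^3$ refer to the relative topology. The slices of $Z\subset I\x\RR^3$ are $Z_t\coloneqq\{x\colon(t,x)\in Z\}$. We call $Z$ \emph{proper} if $Z\cap(J\x\RR^3)$ is compact for every compact $J\subset I$. A \emph{tolerance} is a positive continuous function on $I$.

For $A\subset\RR^3$ and $d>0$, let $\cH^d_\infty(A)$ be the infimum of $\sum r_i^d$ over countable covers of $A$ by open balls of radii $r_i\leq1$. It is non-increasing in $d$, and $\cH^d_\infty(A)=0$ implies $\dim_HA\leq d$.
\end{notation}

\begin{notation}
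We write $\nabla^s\phi$ for the symmetric part of $\nabla\phi$, and $\PP$ for the Leray projector. A \emph{rigid motion} is a field $\rho(x)=k+k'\x x$. For a vector-valued distribution $f$ let
\[
\|f\|_*\coloneqq\sup\left\{\langle f,\phi\rangle\colon\phi\in C_c^\infty(\RR^3;\RR^3),\ |\phi|\leq1,\ |\nabla^s\phi|\leq1\right\}.
\]
\end{notation}

Clearly $\|g+\dv R\|_*\leq\|g\|_{L^1}+\|R\|_{L^1}$ if $R$ is a symmetric matrix field. By Korn's inequality in $L^6$ (see \cite{AcostaDuran}) and Morrey's embedding, for any bounded connected smooth domain $V$,
\begin{equation}\label{eqKorn}
\min_{\rho\text{ rigid}}\|\phi-\rho\|_{C^{1/2}(\overline V)}\leq C_V\max_{\overline V}|\nabla^s\phi|.
\end{equation}
Hence the test functions defining $\|\cdot\|_*$ are equicontinuous. It follows that a sequence of measures with bounded total variation and supports in a fixed ball converges in $\|\cdot\|_*$ whenever it converges weakly.

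\begin{notation}
A \emph{staircase} with $N$ steps is a function $F:I\x\RR\to\RR$ of the following form. There are smooth functions $\ell>0$ and $p_i$ ($i\in\ZZ$) on $I$, with $p_i+\ell\leq p_{i+1}$ and $p_{i+N}=p_i+1$, such that $F(t,\cdot)$ is continuous, increases affinely from $i/N$ to $(i+1)/N$ on the \emph{ramp} $[p_i(t),p_i(t)+\ell(t)]$, and is constant between consecutive ramps.

We write $F[a](t,x)\coloneqq F(t,a(t,x))$, and for $g:\RR\to\RR$ and $\sigma\in[0,1]$,
\[
[g]_\sigma\coloneqq\sup_{0<|y-y'|\leq1}\frac{|g(y)-g(y')|}{|y-y'|^\sigma}.
\]
\end{notation}

The identity $F(t,y)=y$ is a staircase with one step. Given a smooth $s:I\to(0,1)$ and an integer $\mu\geq2$, let $S_\mu$ be the staircase with
\[
N=\mu,\qquad p_i=i/\mu,\qquad\ell(t)=\mu^{-1/s(t)}.
\]
If $F$ has $N$ steps and $N$ divides $\mu$, then $F_\mu(t,y)\coloneqq S_\mu(t,F(t,y))$ is a staircase with $\mu$ steps. Its ramps lie in those of $F$ and have length at most $\mu^{-1/s(t)}$. A \emph{refinement} of $F$ is the result of finitely many (possibly no) such operations, with any choices of $s$ and $\mu$.

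The function $y\mapsto S_\mu(t,y)-y$ takes values in $[0,1/\mu]$ and has Lipschitz constant at most $\mu^{1/s(t)-1}$. Moreover $|\p_tS_\mu|\leq|\ell'|/(\mu\ell)$. Therefore, for $t$ in a compact set and $\sigma\in[0,1]$,
\begin{equation}\label{eqStaircase}
[F_\mu(t)-F(t)]_\sigma\leq C\mu^{\sigma/s(t)-1},\qquad|\p_tS_\mu|\leq C\mu^{-1}\log\mu,
\end{equation}
with $C$ independent of $\mu$ and $\sigma$.

\subsection{Bundles of vortex lines}

We identify a pair of vector fields $(\omega,E)$ on $I\x\RR^3$ with the two-form
\[
\omega_1\,\d x_2\wedge\d x_3+\omega_2\,\d x_3\wedge\d x_1+\omega_3\,\d x_1\wedge\d x_2+\d t\wedge(E\cdot\d x).
\]
This form is closed if and only if
\begin{equation}\label{eqClosed}
\dv\omega=0,\qquad\p_t\omega=\curl E.
\end{equation}
For locally Lipschitz $A$ and $B$, the form $\d A\wedge\d B=\d(A\,\d B)$ is closed and corresponds to $(\nabla A\x\nabla B,\ \p_tA\nabla B-\p_tB\nabla A)$.

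\begin{definition}
A \emph{bundle} consists of a staircase $F$ and finitely many triples $(\chi_j,a_j,b_j)$. Here $\chi_j\in C_c^\infty(I\x\RR^3)$, and $a_j,b_j$ are smooth with $\nabla a_j\x\nabla b_j\neq0$ near $\supp\chi_j$. We require that
\begin{equation}\label{eqBundle}
\sum_j\chi_j\,\d\tilde F[a_j]\wedge\d\tilde F[b_j]
\end{equation}
be closed for every refinement $\tilde F$ of $F$.

The \emph{fields} $(\omega,E)$ of the bundle are given by \eqref{eqBundle} with $\tilde F=F$, and its \emph{velocity} is $u=\curl(-\Delta)^{-1}\omega$. Its \emph{lifetime} is the projection of $\bigcup_j\supp\chi_j$ to $I$. Its \emph{carrier} and \emph{mass} are
\begin{gather*}
K\coloneqq\bigcup_j\left\{(t,x)\in\supp\chi_j\colon a_j(t,x)\text{ and }b_j(t,x)\text{ lie in ramps of }F(t,\cdot)\right\},\\
M(t)\coloneqq\sum_j\int|\chi_j|\,\big|\nabla F[a_j]\x\nabla F[b_j]\big|\,\d x.
\end{gather*}
\end{definition}

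The carrier is compact, $\omega$ and $E$ are bounded and vanish off it, and $\|\omega(t)\|_{L^1}\leq M(t)$. Refining the staircase gives another bundle, whose carrier is contained in $K$.

By splitting the $\chi_j$ with a partition of unity, we may assume for each triple $(\chi,a,b)$ that $x\mapsto(a,b,z)$ is a chart on a ball containing $\supp\chi(t,\cdot)$, where $z$ is one of the Cartesian coordinates. These charts depend smoothly on $t$ and are uniformly bi-Lipschitz. We use them without further comment.

\begin{lemma}\label{lemBundle}
Any bundle has the following properties.
\begin{enumerate}
\item $\omega,E\in C(I;L^p)$ for $1\leq p<\infty$, $u\in C(I;L^2)$, and $\p_tu=\PP E$.
\item For $\Psi\in C^\infty(\RR^3;\RR^3)$, the function $\langle\omega(t),\Psi\rangle$ is smooth, with derivative $\langle E(t),\curl\Psi\rangle$.
\item For every ball $B_r$ of radius $r\leq1$ and every $\sigma\in[0,1]$,
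\begin{equation}\label{eqFrostman}
\int_{B_r}|\omega(t)|\,\d x\leq C[F(t)]_\sigma^2\,r^{1+2\sigma},
\end{equation}
where $C$ depends only on the triples.
\end{enumerate}
\end{lemma}
\begin{proof}
The contribution of a triple is smooth except where $a$ or $b$ is the end of a ramp. At each time this is a null set, so $\omega$ and $E$ are continuous in $L^p$ by dominated convergence. The claims about $u$ follow from $\|u\|_{L^2}\leq C\|\omega\|_{L^{6/5}}$ and \eqref{eqClosed}.

In the chart, a triple contributes to $\langle\omega(t),\Psi\rangle$ an integral
\[
\iiint\Phi(t,a,b,z)\,\p_yF(t,a)\,\p_yF(t,b)\,\d a\,\d b\,\d z,
\]
with $\Phi$ smooth and compactly supported. The ramps move smoothly, so this is smooth in $t$, and \eqref{eqClosed} gives the derivative. Likewise the contribution to the left of \eqref{eqFrostman} is at most a constant times the integral of $\p_yF(t,a)\p_yF(t,b)$ over a cube of side $Cr$.
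\end{proof}

Every smooth exact form with compactly supported primitive comes from a bundle.

\begin{lemma}\label{lemRepresent}
Let $\cV\subset I\x\RR^3$ be open, with slices of measure at most $v$. Let $m\in C_c^\infty(\cV;\RR^3)$, $q\in C_c^\infty(\cV)$ and $L>2\|\nabla m\|_{L^\infty}$. There is a bundle, whose staircase is the identity, with carrier in $\cV$ and
\[
\omega=\curl m,\qquad E=\p_tm+\nabla q,\qquad u=\PP m,\qquad M\leq10Lv.
\]
\end{lemma}
\begin{proof}
These fields correspond to $\d(m\cdot\d x-q\,\d t)$. For $\Lambda>0$,
\[
m\cdot\d x-q\,\d t=m_1\,\d x_1+m_2\,\d x_2+\Big(m_3+\frac q\Lambda\Big)\d x_3-\frac q\Lambda\,\d(x_3+\Lambda t).
\]
If $\Lambda$ is large, each of the four terms has the form $g\,\d b$ with $|\nabla g|\leq L/2$ and $\nabla b$ a coordinate vector. For each term choose a coordinate $x_i$ with $\p_ib=0$. Let $\chi\in C_c^\infty(\cV;[0,1])$ equal $1$ near the supports of $m$ and $q$, and take the triples
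\[
(L\chi,\ x_i+g/L,\ b),\qquad(-L\chi,\ x_i,\ b).
\]
They satisfy $1/2\leq|\nabla a\x\nabla b|\leq3/2$, and together contribute at most $5Lv/2$ to the mass. For any staircase $\tilde F$, their contribution to \eqref{eqBundle} is
\[
L\,\d\big(\tilde F[x_i+g/L]-\tilde F[x_i]\big)\wedge\d\tilde F[b],
\]
because the difference vanishes off $\supp g$. This form is closed, and it equals $\d g\wedge\d b$ when $\tilde F$ is the identity.
\end{proof}

\subsection{Thinning a bundle}

\begin{lemma}\label{lemThin}
Fix a bundle with staircase $F$, a smooth $s:I\to(0,1)$ and $\kappa\in(0,1)$. Let the subscript $\mu$ refer to the bundle with staircase $F_\mu$. As $\mu\to\infty$, the quantities
\begin{gather*}
\|u_\mu-u\|_{L^2},\qquad\|\omega_\mu-\omega\|_*,\qquad\|E_\mu-E\|_*,\qquad|M_\mu-M|,\\
[F_\mu(t)-F(t)]_{(1-\kappa)s(t)},\qquad\cH_\infty^{1+2s(t)+\kappa}\big((K_\mu)_t\big)
\end{gather*}
tend to zero, uniformly for $t$ in the lifetime of the bundle.
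\end{lemma}
\begin{proof}
Consider one triple $(\chi,a,b)$, with contribution $(\omega^j,E^j)$, and put $A=F[a]$, $B=F[b]$. Let $\Theta=\p_yS_\mu(t,A)\,\p_yS_\mu(t,B)$ where $a$ and $b$ both lie in ramps of $F$, and $\Theta=0$ elsewhere. By the chain rule,
\begin{align*}
\omega^j_\mu&=\Theta\,\omega^j,\\
E^j_\mu&=\Theta\,E^j+\chi\,\big((\p_tS_\mu)(t,A)\,\nabla F_\mu[b]-(\p_tS_\mu)(t,B)\,\nabla F_\mu[a]\big).
\end{align*}
The last term is $O(\mu^{-1}\log\mu)$ in $L^1$ by \eqref{eqStaircase}, since $\p_yF_\mu$ is non-negative and has integral $1$ over any unit interval.

On the set where $(a,b)$ lies in a given product of two ramps of $F$, the functions $(A,B,z)$ are smooth coordinates, and $\omega^j$ and $E^j$ are smooth. The product of ramps corresponds to a union of squares of side $1/\mu$ in the $(A,B)$ plane, on each of which $\Theta$ is non-negative and has mean $1$. So if $\Phi$ is Lipschitz on this set and vanishes off $\supp\chi$, the integral of $(\Theta-1)\Phi$ over the set is $O(\mu^{-1}\|\Phi\|_{C^{0,1}})$.

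Take $\Phi=|\omega^j|$, $|E^j|$, $\omega^j\cdot\phi$ and $E^j\cdot\phi$ in turn. We find that $M_\mu\to M$, that $\omega_\mu$ and $E_\mu$ are bounded in $L^1$, and that they converge weakly, all uniformly in $t$. This gives the convergence in $\|\cdot\|_*$.

Next let $\nu=\omega_\mu(t)-\omega(t)$, so that
\[
\|u_\mu(t)-u(t)\|_{L^2}^2=\frac1{4\pi}\iint\frac{\nu(x)\cdot\nu(x')}{|x-x'|}\,\d x\,\d x'.
\]
Let $s_0>0$ be the minimum of $s$ over the lifetime. By \eqref{eqStaircase} and \eqref{eqFrostman}, $\int_{B_r}|\nu|\leq Cr^{1+2s_0}$ uniformly in $\mu$. Split the kernel with a smooth cutoff at distance $r$. The singular part contributes $O(r^{2s_0})$, and for fixed $r$ the smooth part tends to zero by weak convergence. Hence $u_\mu\to u$.

The H\"older seminorm is $O(\mu^{-\kappa})$ by \eqref{eqStaircase}. Finally let $\ell=\mu^{-1/s(t)}$. In each chart, $(K_\mu)_t$ lies in $O(\mu^2)$ boxes of size $\ell\x\ell\x C$. It can therefore be covered by $O(\mu^2/\ell)$ balls of radius $\ell$, and $\mu^2\ell^{-1}\ell^{1+2s(t)+\kappa}=\ell^\kappa\leq\mu^{-\kappa}$.
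\end{proof}

\section{Cancelling forces: Bars and jets in \texorpdfstring{$\RR^3$}{R3}}\label{secForces}

In this section we measure the failure of a family of bundles to solve \eqref{eqEuler}, and construct the perturbations that reduce it.

\subsection{The residual force and its defect}

\begin{notation}
A \emph{configuration} is a family of bundles whose lifetimes are locally finite in $I$. Its $\omega$, $E$, $u$ and $M$ are the sums of those of its bundles. Its carrier $K$ is the union of theirs, and is a proper set. Its \emph{residual force} is
\[
f\coloneqq E+\omega\x u=E+\dv Q(u),\qquad Q(u)\coloneqq u\otimes u-\tfrac12|u|^2\,\id.
\]
\end{notation}

The first expression shows that $f\in C(I;L^1)$ and that $f(t)$ is supported in $K_t$, although $u$ is not. The second shows that $f$ depends continuously, in $\|\cdot\|_*$, on $E$ in $\|\cdot\|_*$ and on $u\in L^2$. Since $\p_tu=\PP E$, for $\phi$ as in Definition \ref{defWeak} we have
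\begin{equation}\label{eqForced}
\iint u\cdot\p_t\phi+u\otimes u:\nabla\phi=-\iint f\cdot\phi.
\end{equation}

\begin{definition}
Let $f$ be a compactly supported vector-valued distribution. We call $f$ \emph{balanced} if $\langle f,\rho\rangle=0$ for every rigid motion $\rho$. For an open set $U$, the \emph{defect} $\cD(f,U)\in[0,\infty]$ is the infimum of those $c\geq0$ for which there is a compact $H\subset U$ with
\begin{equation}\label{eqDefect}
|\langle f,\phi\rangle|\leq c\max_H|\nabla^s\phi|\quad\text{for all }\phi\in C^\infty(\RR^3;\RR^3).
\end{equation}
A \emph{channel} is an open set $\cO\subset I\x\RR^3$ whose slices are non-empty and connected.
\end{definition}

The defect plays the role of the $L^1$ norm of a Reynolds stress confined to $U$. It is subadditive in $f$ and non-increasing in $U$, and it is finite only if $f$ is balanced.

\begin{lemma}\label{lemDefect}
Let $U\subset\RR^3$ be open and connected.
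\begin{enumerate}
\item For each compact $Z\subset U$ there are a constant $C$ and a compact $H\subset U$ such that \eqref{eqDefect} holds with $c=C\|f\|_*$, for all balanced $f$ supported in $Z$.
\item If $Z$ is a proper set contained in a channel $\cO$, there is a continuous function $C(t)$ such that $\cD(f,\cO_t)\leq C(t)\|f\|_*$ for all balanced $f$ supported in $Z_t$.
\item Let $Z$ be proper with $Z_{t_0}\subset U$. Let $f(t)$ be balanced, supported in $Z_t$ and continuous in $\|\cdot\|_*$. If $\cD(f(t_0),U)<c$, then $f(t)$ satisfies \eqref{eqDefect} for all $t$ near $t_0$, with a single compact $H\subset U$.
\item If $R\in L^1$ is symmetric and $\dv R$ has compact support, then $\cD(\dv R,\RR^3)\leq\|R\|_{L^1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1, choose a bounded connected smooth domain $V$ with $Z\subset V$ and $H=\overline V\subset U$, and let $\chi\in C_c^\infty(V)$ equal $1$ near $Z$. Then $\langle f,\phi\rangle=\langle f,\chi(\phi-\rho)\rangle$ for any rigid motion $\rho$, and we apply \eqref{eqKorn}.

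For 2, apply 1 to a compact neighbourhood of $Z_{t_0}$ in $\cO_{t_0}$. For $t$ near $t_0$ this neighbourhood contains $Z_t$, and $H\subset\cO_t$. So the best constant is locally bounded. For 3, apply 1 in the same way to $f(t)-f(t_0)$.

For 4, let $\chi_L=\chi(\cdot/L)$ equal $1$ on $B_L$ and be supported in $B_{2L}$. For a rigid motion $\rho$, the field $\nabla^s(\chi_L\rho)$ is bounded independently of $L\geq1$ and vanishes on $B_L$. Letting $L\to\infty$ shows that $\dv R$ is balanced. Now test with $\chi_L(\phi-\rho)$, and use \eqref{eqKorn} rescaled to $B_{2L}$. For large $L$ this gives \eqref{eqDefect} with $H=\overline{B_{2L}}$ and $c=\|R\|_{L^1}+C\|R\|_{L^1(\RR^3\setminus B_L)}$.
\end{proof}

By part 4, the residual force of a configuration is balanced if and only if $E$ is.

\subsection{Resolving a force into bars}

\begin{notation}
For points $a\neq b$, the \emph{bar} $\beta_{ab}$ is the measure
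\[
\beta_{ab}\coloneqq\frac{\delta_b-\delta_a}{|b-a|}\,\xi,\qquad\xi=\frac{b-a}{|b-a|}.
\]
We say that it lies in a set if the segment $[a,b]$ does. A \emph{truss} is a finite sum $\tau=\sum_ic_i\beta_{a_ib_i}$ with real coefficients. Its \emph{cost} is $\sum_i|c_i|$, and its \emph{endpoints} are the $a_i$ and $b_i$.
\end{notation}

Note that $\langle\beta_{ab},\phi\rangle$ is the average of $\xi\cdot(\nabla^s\phi)\xi$ over $[a,b]$. The important feature of the next lemma is that the set of permitted endpoints does not depend on the accuracy of the approximation.

\begin{lemma}\label{lemTruss}
There is an absolute constant $C_1\geq1$ with the following property. Let $Z\subset H$ be compact, let $f\in L^1$ be supported in $Z$ and satisfy \eqref{eqDefect}, and let $\lambda>0$. Then $f$ is the limit in $\|\cdot\|_*$ of trusses with cost at most $C_1(c+\lambda\|f\|_{L^1})$, with endpoints in $Z\cup\lambda\ZZ^3$, and with bars within distance $C_1\lambda$ of $H$.
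\end{lemma}
\begin{proof}
Let $\cB$ be the set of bars $\beta_{ab}$ with
\[
a\in Z\cup\lambda\ZZ^3,\quad b\in\lambda\ZZ^3,\quad\lambda\leq|a-b|\leq6\lambda,\quad\dist(a,H)\leq10\lambda.
\]
Fix a smooth $\phi$ and put $\cN=\sup_{\beta\in\cB}|\langle\beta,\phi\rangle|$. Divide each cube of the lattice $\lambda\ZZ^3$ into six tetrahedra in the standard way, and let $\phi_\lambda$ be the continuous piecewise affine interpolant of $\phi$.

A quadratic form on $\RR^3$ is determined by its values on the six edges of a tetrahedron. Hence $|\nabla^s\phi_\lambda|\leq C\cN$ on the $6\lambda$-neighbourhood of $H$. Applying \eqref{eqDefect} to mollifications of $\phi_\lambda$ gives $|\langle f,\phi_\lambda\rangle|\leq Cc\,\cN$.

Now let $x\in Z$, and for $i=1,2,3$ let $b_i$ be a lattice point nearest to $x+5\lambda e_i$. Since $\phi-\phi_\lambda$ vanishes at $b_i$ and $\beta_{xb_i}\in\cB$,
\[
|(\phi-\phi_\lambda)(x)\cdot(b_i-x)|=|b_i-x|^2\,|\langle\beta_{xb_i},\phi-\phi_\lambda\rangle|\leq C\lambda^2\cN.
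\]
The matrix with rows $(b_i-x)/\lambda$ differs from $5\,\id$ by at most $1/2$ in each entry. So $|\phi-\phi_\lambda|\leq C\lambda\cN$ on $Z$, and altogether
\[
|\langle f,\phi\rangle|\leq C\big(c+\lambda\|f\|_{L^1}\big)\sup_{\beta\in\cB}|\langle\beta,\phi\rangle|.
\]
By the Hahn--Banach theorem, $f$ is in the weak closure of the trusses made from $\cB$ with cost at most $C(c+\lambda\|f\|_{L^1})$. Their bars have length at least $\lambda$, so they form a bounded set of measures on a compact set. Thus $f$ is the weak limit of a sequence of them, and hence also the limit in $\|\cdot\|_*$.
\end{proof}

\subsection{A jet that runs along a truss}

\begin{lemma}\label{lemJet}
Let $\tau$ be a truss with cost $c>0$, let $J\subset I$ be open, and let $\theta\in C_c^\infty(J)$. For small $\eps>0$ there is a bundle with lifetime in $J$, velocity $w$ and balanced field $E$ such that the following hold as $\eps\to0$, uniformly in $t$.
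\begin{enumerate}
\item The mass tends to zero. Each slice of the carrier lies within $O(\eps^2)$ of a set consisting of the endpoints of $\tau$ and one further point on one of its bars.
\item $\|E+\dv Q(w)+\theta^2\tau\|_*\to0$.
\item $\|w-w_0\|_{L^2}\to0$, for a field $w_0$ with $\|w_0(t)\|_{L^2}^2\leq4c\,\theta(t)^2$ and $|\supp w_0(t)|\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Two profiles.} Bars occur with both signs, so we need two profiles. Write $z=(z',z_3)$. Let $\zeta\in C_c^\infty(\RR^2)$ be radial and non-zero, let $A(z')$ be either $\zeta e_1$ or $\zeta e_3$, and put $X=\Delta\curl A$.

In the first case $X$ is parallel to $e_3$, and we set $\Pi=0$. In the second case $X$ is a circular flow in the $z'$ plane, and we set $\Pi(z')=-\int_{|z'|}^\infty|X|^2r^{-1}\,\d r$. In both cases $\Pi\in C_c^\infty(\RR^2)$ and $\dv(X\otimes X)+\nabla\Pi=0$. The function $n=X_3^2+\Pi$ has integral $\int|X|^2$ over $\RR^2$ in the first case, and $-\frac12\int|X|^2$ in the second. We normalise $\zeta$ so that $\int n=1$ and $\int n=-1$ respectively. Then $\int|X|^2\leq2$.

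Fix $\psi\in C_c^\infty(\RR)$ with $\int\psi^2=1$, and define
\begin{gather*}
W_0=\eps^{-7}\psi(z_3/\eps^2)X(z'/\eps^6),\qquad(n_\eps,\Pi_\eps)=\eps^{-14}\psi(z_3/\eps^2)^2\,(n,\Pi)(z'/\eps^6),\\
V=\eps^{11}\curl\big[\psi(z_3/\eps^2)A(z'/\eps^6)\big],\qquad W=\Delta V=2\dv\nabla^sV.
\end{gather*}
These are supported in an open cylinder of diameter $O(\eps^2)$ and volume $O(\eps^{14})$. The field $W$ is divergence free, $\|W_0\|_{L^2}^2\leq2$, and $\int n_\eps=\pm1$. For either profile, a direct calculation gives
\begin{equation}\label{eqJet}
\dv(W_0\otimes W_0)+\nabla\Pi_\eps=(\p_3n_\eps)\,e_3.
\end{equation}
A derivative in $z'$ costs $\eps^{-6}$ and a derivative in $z_3$ costs $\eps^{-2}$. Since $W_0$ is the part of $W$ with no derivative on $\psi$,
\begin{equation}\label{eqJetBounds}
\begin{gathered}
\|W-W_0\|_{L^2}\lesssim\eps^4,\qquad\|\nabla V\|_{L^1}+\|\p_3\nabla V\|_{L^1}\lesssim\eps^{11},\qquad\|\nabla W\|_{L^\infty}\lesssim\eps^{-13},\\
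\|n_\eps\|_{L^1}\lesssim1,\qquad\|n_\eps\|_{L^2}\lesssim\eps^{-7},\qquad\|\nabla n_\eps\|_{L^\infty}\lesssim\eps^{-20}.
\end{gathered}
\end{equation}

\emph{The motion.} Write $\tau=\sum_ic_i\beta_{a_ib_i}$ with $c_i\neq0$, and let $\xi_i$ be the direction of the $i$th bar. For this bar take the profile with $\int n=\operatorname{sgn}c_i$, rotated so that $e_3$ becomes $\xi_i$. We mark the resulting fields with a superscript $i$.

Divide $(0,1)$ into intervals of lengths $|c_i|/c$. Choose smooth $g_i$, supported in the interior of the $i$th interval, with $\int g_i^2=|c_i|$ and $g_i^2\leq2c$. For $\sigma\in[0,1)$ set
\begin{align*}
y_i(\sigma)&=a_i+\frac{b_i-a_i}{|c_i|}\int_0^\sigma g_i^2,\\
P_i(\sigma,x)&=\frac{|c_i|}{|b_i-a_i|}\Big(n^i_\eps(x-y_i(\sigma))-(1-\sigma)\,n^i_\eps(x-a_i)-\sigma\,n^i_\eps(x-b_i)\Big)\xi_i,
\end{align*}
and extend $g_i$, $y_i$ and $P_i$ with period $1$. For each $\sigma$, at most one $y_i(\sigma)$ is not an endpoint. Let
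\[
D_i(x)=\frac{|c_i|}{|b_i-a_i|}\big(n^i_\eps(x-a_i)-n^i_\eps(x-b_i)\big)\xi_i.
\]
Then $P_i=(\sigma-k)D_i$ for $\sigma$ near an integer $k$, so $P_i$ is smooth. Moreover
\begin{equation}\label{eqCarrier}
\p_\sigma P_i=D_i-g_i^2\,(\xi_i\cdot\nabla n^i_\eps)(x-y_i)\,\xi_i,\qquad\|D_i+c_i\beta_{a_ib_i}\|_*\to0.
\end{equation}
If $\rho$ is a rigid motion, then $\xi_i\cdot\rho$ is invariant under translation along $\xi_i$. The three coefficients in $P_i$ sum to zero, so $P_i(\sigma,\cdot)$ is balanced.

\emph{The bundle.} With $\sigma=\eps^{-9}t$, define
\[
m_i=\theta g_i\,W^i(x-y_i)+\eps^9\theta^2P_i,\qquad q_i=\theta^2g_i^2\,\big(\Pi^i_\eps+\tfrac12|W^i_0|^2\big)(x-y_i).
\]
Apply Lemma \ref{lemRepresent} to $(m_i,q_i)$. For $\cV$ take the open subset of $J\x\RR^3$ whose slices are the unions of the three cylinders centred at $a_i$, $b_i$ and $y_i$. We have $\|\nabla m_i\|_{L^\infty}\lesssim\eps^{-13}$ and $v\lesssim\eps^{14}$, so the mass is $O(\eps)$. Collecting the triples for all $i$ gives a bundle that satisfies part 1.

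Let $w_0=\sum_i\theta g_iW_0^i(x-y_i)$. At most one term is non-zero at any time. Since $w=\sum_i\PP m_i$ and $\PP W^i=W^i$, \eqref{eqJetBounds} gives $\|w-w_0\|_{L^2}\lesssim\eps^2$. This proves part 3.

Finally, by \eqref{eqJet} and \eqref{eqCarrier},
\[
E+\dv Q(w_0)=\sum_i\Big(\theta^2D_i+\eps^9(\theta^2)'P_i+2\dv\p_t\big[\theta g_i\nabla^sV^i(x-y_i)\big]\Big).
\]
The point $y_i$ moves along $\xi_i$, so the symmetric matrix in the last term is $O(\eps^{-9}\eps^{11})$ in $L^1$. The middle term is $O(\eps^9)$ in $L^1$, and $\|Q(w)-Q(w_0)\|_{L^1}\lesssim\eps^2$. Part 2 follows from \eqref{eqCarrier}. The field $E$ is balanced because $m_i(t)$ and $\nabla q_i(t)$ are balanced for every $t$.
\end{proof}

\subsection{Adjusting the energy and the impulses}

\begin{lemma}\label{lemEnergy}
Let $J\subset I$ be open, $\alpha\in C_c^\infty(J)$, and let $B$ be an open ball. For small $\eps>0$ there is a bundle with carrier in $J\x B$, velocity $w$ and balanced field $E$, such that $\|w(t)\|_{L^2}=|\alpha(t)|$. As $\eps\to0$, its mass, $\|E+\dv Q(w)\|_*$ and $|\supp w(t)|$ tend to zero uniformly in $t$.
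\end{lemma}
\begin{proof}
By Gavrilov's theorem \cite{Gavrilov} there are $X\in C_c^\infty(\RR^3;\RR^3)$, non-zero and divergence free, and $\Pi\in C_c^\infty(\RR^3)$ with $\dv(X\otimes X)+\nabla\Pi=0$. Since $\int X=0$, replacing $X$ by the difference of two disjoint translates gives a balanced field with the same properties. We normalise it in $L^2$.

Let $x_0$ be the centre of $B$ and $z=(x-x_0)/\eps$. Apply Lemma \ref{lemRepresent} to
\[
m=\alpha(t)\eps^{-3/2}X(z),\qquad q=\alpha(t)^2\eps^{-3}\big(\Pi+\tfrac12|X|^2\big)(z).
\]
Then $w=m$, the mass is $O(\eps^{1/2})$, and $E+\dv Q(w)=\p_tm$ is $O(\eps^{3/2})$ in $L^1$.
\end{proof}

If $u\in C(I;L^2)$ is fixed and $w$ comes from Lemma \ref{lemJet} or \ref{lemEnergy}, then $\int|u||w|\,\d x\to0$ uniformly in $t$. Indeed the functions $|u(t)|^2$ are equi-integrable for $t$ in a compact set. Hence, uniformly in $t$,
\begin{equation}\label{eqDecouple}
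\langle u,w\rangle\to0,\qquad\|Q(u+w)-Q(u)-Q(w)\|_{L^1}\to0.
\end{equation}

\begin{notation}
A \emph{reservoir} in a channel $\cO$ is a set $\cA=\bigcup_i\overline{J_i}\x\overline{B_i}\subset\cO$. Here the $B_i$ are open balls, and the $J_i$ form a locally finite cover of $I$ by open intervals with compact closures. We fix $\vartheta_i\in C_c^\infty(J_i)$ with $\sum_i\vartheta_i^2=1$.

Let $\Psi_1,\ldots,\Psi_6$ be the fields $\frac12e_k\x x$ and $-\frac12|x|^2e_k$, for $k=1,2,3$. Their curls $\rho_1,\ldots,\rho_6$ form a basis of the rigid motions.
\end{notation}

Every channel contains a reservoir, and the radii of its balls may be taken as small as we like.

\begin{lemma}\label{lemImpulse}
Let $\cA$ be a reservoir and let $k:I\to\RR^6$ be smooth. There is a configuration with carrier in $\cA$ and $\langle E(t),\rho_l\rangle=-k_l'(t)$ for each $l$. We may take $M+\|u\|_{L^2}+\|E\|_{L^1}$ below any given tolerance, provided that $|k|+|k'|$ is below a suitable tolerance.
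\end{lemma}
\begin{proof}
Choose $b_{il}\in C_c^\infty(B_i;\RR^3)$ with $\langle b_{il},\rho_{l'}\rangle=\delta_{ll'}$. For each $i$, apply Lemma \ref{lemRepresent} to $m=-\vartheta_i^2\sum_lk_lb_{il}$ and $q=0$.
\end{proof}

\section{Flows of prescribed dimension}\label{secIteration}

In this section we prove a general existence theorem, from which Theorems \ref{thmFilament}, \ref{thmDensity} and \ref{thmCauchy} will follow. Fix a continuous $e:I\to\RR$, and let $c_0\coloneqq1/(128C_1)$, with $C_1$ as in Lemma \ref{lemTruss}.

\begin{definition}
The \emph{energy gap} of a configuration $\cC$ is $G(t)\coloneqq e(t)-\|u(t)\|_{L^2}^2$. If $\cO$ is a channel containing the carrier of $\cC$, we call $(\cC,\cO)$ \emph{admissible} if
\[
\cD(f(t),\cO_t)<c_0G(t)\quad\text{for all }t\in I.
\]
\end{definition}

For an admissible pair, $G$ is a tolerance, and $f$ and $E$ are balanced.

\begin{theorem}\label{thmGeneral}
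Let $(\cC,\cO)$ be admissible, let $h$ be a dimension profile, and let $\eta$ be a tolerance. There is a weak solution $\tilde u$ on $I$ such that, for every $t$, the vorticity $\tilde\omega(t)$ has pure dimension $h(t)$ and is supported in $\cO_t$, and
\begin{gather*}
\|\tilde u(t)\|_{L^2}^2=e(t),\qquad\|\tilde u(t)-u(t)\|_{L^2}\leq2G(t)^{1/2},\\
|\tilde\omega(t)|(\RR^3)\leq M(t)+\eta(t),\qquad\|\tilde\omega(t)-\omega(t)\|_*\leq\eta(t).
\end{gather*}
\end{theorem}

\subsection{The inductive step}

\begin{proposition}\label{propStep}
Let $(\cC,\cO)$ be admissible, let $s:I\to(0,1)$ be smooth, let $\kappa\in(0,1)$, and let $\eta$ be a tolerance. Put $d=1+2s+\kappa$. There is an admissible pair $(\cC',\cO')$, in which $\cC'$ consists of one refinement of each bundle of $\cC$ together with new bundles, such that for all $t$:
\begin{enumerate}
\item $\overline{\cO'_t}$ is a compact subset of $\cO_t$, and $\cH^{d(t)}_\infty(\overline{\cO'_t})<2\kappa$;
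\item $G'<\eta$, $\ \|u'-u\|_{L^2}^2\leq G$ and $\|\omega'-\omega\|_*\leq\eta$;
\item the masses of the new bundles and the absolute changes in the masses of the old ones sum to at most $\eta$;
\item if the staircase $F$ of an old bundle is replaced by $\tilde F$, then $[\tilde F(t)-F(t)]_{(1-\kappa)s(t)}\leq\kappa$ on the lifetime of that bundle.
\end{enumerate}
\end{proposition}
\begin{proof}
We will make locally finite families of modifications. Each modification takes place on a compact set of times, and its errors tend uniformly to zero with a parameter once the earlier modifications are fixed. We perform them one after another, and allow the $n$th to use the fraction $2^{-n}$ of a given tolerance. In this way the total errors can be kept below any tolerance chosen beforehand. We refer to such errors as \emph{negligible}.

Set $G_*=\min(\eta,G)/8$. We will arrange that $G_*<G'<3G_*$.

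\medskip
\emph{Step 1: thinning.} Fix a reservoir $\cA\subset\cO$ whose radii sum to less than $\kappa/2$. Refine each bundle of $\cC$ by Lemma \ref{lemThin}, and let $\hat\omega$ and $\hat E$ be the resulting fields. By Lemma \ref{lemBundle} the functions $k_l=\langle\hat\omega-\omega,\Psi_l\rangle$ are smooth, with $k_l'=\langle\hat E-E,\rho_l\rangle$. Both $k$ and $k'$ are negligible. Add the configuration given by Lemma \ref{lemImpulse}, and call the result $\cC^1$.

The field $E^1$ is balanced. The changes in $u$, in the masses, and in $\omega$ and $f$ measured by $\|\cdot\|_*$, are negligible, and part 4 holds. The carrier $K^1$ lies in the fixed proper set $K\cup\cA$. So by Lemma \ref{lemDefect}.2 and Lemma \ref{lemThin} we may assume that
\begin{equation}\label{eqStepOne}
\cD(f^1(t),\cO_t)<2c_0G(t),\qquad\cH_\infty^{d(t)}(Z_t)<\kappa,\qquad\text{where }Z\coloneqq K^1\cup\cA.
\end{equation}
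We may also assume that $G^1>7G/8$ and $|\langle u^1-u,u\rangle|<G_*/4$. From now on $\cC^1$ is fixed.

\medskip
\emph{Step 2: the nodes.} Let $t_0\in I$. By Lemma \ref{lemDefect}.3 there is a compact $H\subset\cO_{t_0}$ such that, for $t$ near $t_0$, we have $Z_t\subset H$ and $f^1(t)$ satisfies \eqref{eqDefect} with $c=3c_0G(t)$. Choose $\lambda$ so small that, for $t$ near $t_0$, we have $\lambda\|f^1(t)\|_{L^1}\leq c_0G(t)$ and the closed $C_1\lambda$-neighbourhood of $H$ lies in $\cO_t$. Now apply Lemma \ref{lemTruss}.

This yields a locally finite cover of $I$ by open intervals $L_j$ with compact closures, compact sets $H_j$ with $\overline{L_j}\x H_j\subset\cO$, and finite sets $Y_j\subset H_j$, with the following property.
\begin{equation}\label{eqTrusses}
\parbox{0.82\textwidth}{For $t\in L_j$, $f^1(t)$ is a limit in $\|\cdot\|_*$ of trusses with cost at most $G(t)/32$, bars in $H_j$, and endpoints in $Z_t\cup Y_j$.}
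\end{equation}
We enlarge $Z$ by adding the sets $\overline{L_j}\x Y_j$. It remains a proper set contained in $\cO$. Each slice gains only finitely many points, so the bound on $\cH_\infty^{d(t)}(Z_t)$ in \eqref{eqStepOne} still holds. Let $\widehat H=\bigcup_j\overline{L_j}\x H_j$.

\medskip
\emph{Step 3: a family of thin domains.} We claim that there are tolerances $r$ and $\Gamma$ with the following property. For $t\in I$ and $y_1,y_2\in\widehat H_t$, let
\[
Z(t,y)=\{x\colon\dist((t,x),Z)\leq r(t)\}\cup\overline{B_{r(t)}(y_1)}\cup\overline{B_{r(t)}(y_2)}.
\]
Then there is a bounded connected open set $U\supset Z(t,y)$ such that
\begin{equation}\label{eqDomains}
\overline U\subset\cO_t,\qquad\cH_\infty^{d(t)}(\overline U)<\kappa,\qquad\cD(g,U)\leq\Gamma(t)\|g\|_*
\end{equation}
for all balanced $g$ supported in $Z(t,y)$.

To see this, fix $t_0$ and $y_1^0,y_2^0\in\widehat H_{t_0}$. The compact set $Z_{t_0}\cup\{y^0_1,y^0_2\}$ has a finite cover by open balls with $\sum r_i^{d(t_0)}<\kappa$. Cover it again by finitely many small closed balls that lie in $\cO_{t_0}$ and in the first cover. Since $\cO_{t_0}$ is connected, we can join the closed balls by polygonal paths in $\cO_{t_0}$. These paths are null for $\cH_\infty^{d(t_0)}$, because $d(t_0)>1$.

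Let $U$ be a small connected neighbourhood of the resulting connected compact set. It satisfies the first two conditions in \eqref{eqDomains} at $t_0$, and hence for $t$ near $t_0$. If $(t,y)$ is near $(t_0,y^0)$ and $r(t)$ is small, then $Z(t,y)$ lies in a fixed compact subset of $U$. So Lemma \ref{lemDefect}.1 gives the third condition with a fixed constant. Finally, the triples $(t,y_1,y_2)$ with $t$ in a compact interval form a compact set. Thus $r$ and $\Gamma$ can be chosen uniformly on compact intervals, and the claim follows.

Note that $\Gamma$ has been fixed before any truss is chosen. Put $\delta=c_0G_*/(4\Gamma)$.

\medskip
\emph{Step 4: cancelling the force.} Choose a locally finite cover of $I$ by open intervals $I_n$ with compact closures, no three of which meet. Choose $t_n\in I_n$, and $\theta_n\in C_c^\infty(I_n)$ with $\sum\theta_n^2=1$. We take each $I_n$ inside some $L_j$, and so short that for $t\in I_n$,
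\[
|t-t_n|<r(t)/2,\qquad G(t_n)\leq2G(t),\qquad\|f^1(t)-f^1(t_n)\|_*<\delta(t).
\]
By \eqref{eqTrusses} there is a truss $\tau_n$ with cost at most $G(t_n)/32$, bars in $H_j$ and endpoints in $Z_{t_n}$, such that $\|f^1(t_n)-\tau_n\|_*<\inf_{I_n}\delta$.

For each non-zero $\tau_n$, add the bundle given by Lemma \ref{lemJet} for $\tau_n$, $I_n$ and $\theta_n$. Call the result $\cC^2$. By that lemma and \eqref{eqDecouple}, its residual force differs negligibly from $f^1-\sum\theta_n^2\tau_n$. Up to a negligible error, $\|u^1\|_{L^2}^2$ increases by at most $4\sum\theta_n^2G(t_n)/32\leq G/4$. Writing $f^{(2)}$ and $G^{(2)}$ for the residual force and gap of $\cC^2$, we may therefore assume that
\[
\|f^{(2)}\|_*<3\delta,\qquad G^{(2)}>G/2\geq4G_*.
\]
At any time at most two of the new bundles are alive. So by Lemma \ref{lemJet}.1 we may also assume that each slice of the carrier lies in $Z(t,y)$, for some $y_1,y_2\in\widehat H_t$.

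\medskip
\emph{Step 5: the energy.} Choose a smooth function $\alpha$ with $|\alpha^2-(G^{(2)}-2G_*)|<G_*/2$. For each cylinder of the reservoir, add the bundle given by Lemma \ref{lemEnergy} for $\vartheta_i\alpha$ and $J_i\x B_i$. This defines $\cC'$. Its residual force $f'$ is balanced, and by \eqref{eqDecouple} we may assume that
\[
\|f'\|_*<4\delta,\qquad G_*<G'<3G_*.
\]
Since $\cA\subset Z$, each slice $K'_t$ still lies in some $Z(t,y)$.

The bundles added in Steps 4 and 5 have negligible mass, and their velocities have negligible inner product with $u$. This gives part 3, the bound on $\omega'-\omega$, and $|\langle u'-u,u\rangle|<G_*/2$. Hence
\[
\|u'-u\|_{L^2}^2=G-G'-2\langle u'-u,u\rangle\leq G,
\]
which completes part 2.

\medskip
\emph{Step 6: the new channel.} For each $t$, Step 3 gives a bounded connected open set $U$ with
\[
K'_t\cup Z_t\subset U,\qquad\overline U\subset\cO_t,\qquad\cH_\infty^{d(t)}(\overline U)<\kappa,\qquad\cD(f'(t),U)<c_0G'(t).
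\]
The last inequality holds because $4\Gamma\delta=c_0G_*$. By Lemma \ref{lemDefect}.3, these four properties persist at nearby times with the same $U$. So there is a locally finite cover of $I$ by open intervals $I'_n$, no three of which meet, and sets $U_n$ having the four properties for all $t\in I_n'$.

Let $\cO'=\bigcup_nI_n'\x U_n$. Each slice is a union of at most two connected sets, both containing the non-empty set $Z_t$. Hence $\cO'$ is a channel, $(\cC',\cO')$ is admissible, and part 1 holds.
\end{proof}

\subsection{The limit and its dimension}

\begin{proof}[Proof (of Theorem \ref{thmGeneral})]
By truncating and smoothing the functions $h_k$ in Definition \ref{defPure}, we find smooth $s_k:I\to(0,1)$ with
\begin{equation}\label{eqLiminf}
h(t)=\liminf_{k\to\infty}\,(1+2s_k(t))\quad\text{for all }t.
\end{equation}
Start from $(\cC_0,\cO_0)=(\cC,\cO)$. For $k\geq1$, obtain $(\cC_k,\cO_k)$ from $(\cC_{k-1},\cO_{k-1})$ by Proposition \ref{propStep}, with
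\[
s=s_k,\qquad\kappa=2^{-k},\qquad\eta_k=4^{-k}\min(\eta,G).
\]

\emph{Convergence.} We have $\|u_{k+1}-u_k\|_{L^2}\leq G_k^{1/2}\leq2^{-k}G^{1/2}$. So $u_k$ converges in $L^2$, locally uniformly in time, to a divergence-free $\tilde u\in C(I;L^2)$. It satisfies $\|\tilde u\|_{L^2}^2=e$ and $\|\tilde u-u\|_{L^2}\leq2G^{1/2}$. By admissibility,
\[
|\langle f_k(t),\phi\rangle|\leq c_0G_k(t)\|\nabla^s\phi\|_{L^\infty}.
\]
We may therefore pass to the limit in \eqref{eqForced}, and $\tilde u$ is a weak solution.

For every $t$, $\omega_k(t)\to\tilde\omega(t)$ as distributions. Also $\|\omega_k\|_{L^1}\leq M+\eta$ and $\|\omega_k-\omega\|_*\leq\eta$. Hence $\tilde\omega(t)$ is a finite measure satisfying the same bounds. It is non-zero because $e(t)>0$. Fix $t$ for the rest of the proof.

\emph{The upper bound.} The channels are nested, so $\supp\tilde\omega(t)\subset\overline{(\cO_k)_t}$ for all $k\geq1$. In particular the support is a compact subset of $\cO_t$. If $D>h(t)$, then by \eqref{eqLiminf} we have $1+2s_k(t)+2^{-k}<D$ for infinitely many $k$. For those $k$,
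\[
\cH_\infty^D(\supp\tilde\omega(t))\leq2^{1-k}.
\]
Thus $\dim_H\supp\tilde\omega(t)\leq h(t)$.

\emph{The lower bound.} Let $A$ be a Borel set with $\dim_HA<h(t)$. If $h(t)=1$ put $\sigma=0$. Otherwise choose $\sigma>0$ with $\dim_HA<1+2\sigma<h(t)$. In both cases $(1-2^{-k})s_k(t)\geq\sigma$ for all large $k$.

Fix $j$. Only finitely many bundles of $\cC_j$ are alive at time $t$. By Proposition \ref{propStep}.4, the seminorms $[\,\cdot\,]_\sigma$ of their staircases at time $t$ stay bounded through all later refinements. For $k>j$ write $\omega_k(t)=\nu_k+\nu_k'$, where $\nu_k$ comes from the refinements of these bundles. By \eqref{eqFrostman} and Proposition \ref{propStep}.3,
\[
\int_{B_r}|\nu_k|\leq Cr^{1+2\sigma}\quad(r\leq1),\qquad\|\nu_k'\|_{L^1}\leq\sum_{i>j}\eta_i(t)\leq4^{-j}\eta(t),
\]
where $C$ depends on $j$, $t$ and $\sigma$, but not on $k$.

Let $V$ be a union of open balls of radii $r_i\leq1$ that covers $A$. Then
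\[
|\tilde\omega(t)|(A)\leq|\tilde\omega(t)|(V)\leq\liminf_{k\to\infty}\int_V|\omega_k(t)|\leq C\sum_ir_i^{1+2\sigma}+4^{-j}\eta(t).
\]
The sum can be made arbitrarily small, since $\dim_HA<1+2\sigma$. Letting $j\to\infty$ afterwards gives $|\tilde\omega(t)|(A)=0$. As $\tilde\omega(t)\neq0$, it also follows that $\dim_H\supp\tilde\omega(t)\geq h(t)$.
\end{proof}

\section{Filaments and the initial value problem}

It remains to exhibit admissible pairs to which Theorem \ref{thmGeneral} can be applied.

\subsection{Filaments around a moving curve}\label{secFilaments}

Condition \eqref{eqImpulses} says that $\oint_{\gamma_t}\Psi_l\cdot\d x$ is constant for each $l$. To check it for the binormal flow $\p_t\gamma=\gamma'\x\gamma''$, parametrised by arclength, note that the time derivative of this integral is
\[
\oint\rho_l\cdot(\p_t\gamma\x\gamma')=\oint\rho_l\cdot\gamma''=-\oint\gamma'\cdot(\nabla^s\rho_l)\gamma'=0.
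\]

\begin{proof}[Proof (of Theorem \ref{thmFilament})]
Let $I=[0,T]$ and $\cO=\{(t,x)\colon\dist(x,\gamma_t)<\eps\}$, and fix a reservoir in this channel. Choose a smooth, positively oriented, orthonormal normal frame $(n_1,n_2)$ along the curves. For small $r>0$, the formula
\[
x=\gamma_t(\sigma)+r\big(a\,n_1(t,\sigma)+b\,n_2(t,\sigma)\big),\qquad|a|,|b|<1,
\]
defines smooth functions $a$ and $b$ on a tube inside $\cO$.

Let $F$ be the staircase with one step and ramps $[i,i+\frac12]$. Let $\chi=\chi_0(a,b)$, where $\chi_0\in C_c^\infty((-\frac12,1)^2)$ equals $1$ near $[0,\frac12]^2$. For any refinement $\tilde F$, the function $\chi$ is locally constant near the support of $\d\tilde F[a]\wedge\d\tilde F[b]$ in the tube. So $F$ and $(\chi,a,b)$ form a bundle.

Let $\gamma_t^{a,b}$ be the parallel curve on which $a$ and $b$ are constant. By the coarea formula,
\[
\langle\omega(t),\phi\rangle=4\int_0^{1/2}\!\!\int_0^{1/2}\oint_{\gamma_t^{a,b}}\phi\cdot\d x\ \d a\,\d b,
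\]
and $M(t)$ is the corresponding average of lengths. Thus this bundle satisfies the two estimates in part 3 of the theorem, with $O(r)$ in place of $\eps$.

The functions $k_l=\langle\omega,\Psi_l\rangle-\oint_{\gamma_t}\Psi_l\cdot\d x$ tend to zero in $C^1([0,T])$ as $r\to0$. By \eqref{eqImpulses}, $k_l'=\langle E,\rho_l\rangle$. Add the configuration from Lemma \ref{lemImpulse}. For small $r$, we obtain a configuration $\cC$ with balanced residual force that satisfies the two estimates with $\eps/2$.

By Lemma \ref{lemDefect}.2, $\cD(f(t),\cO_t)$ is bounded on $[0,T]$. So $(\cC,\cO)$ is admissible whenever
\[
e>e_0\coloneqq\sup_t\left(\|u(t)\|_{L^2}^2+c_0^{-1}\cD(f(t),\cO_t)\right).
\]
Now apply Theorem \ref{thmGeneral} with $\eta=\eps/2$.
\end{proof}

\subsection{Approximating a given solution}\label{secDensity}

From here on we use the channel $I\x\RR^3$. Let $\varphi_\ell=\ell^{-3}\varphi(\cdot/\ell)$, where $\varphi$ is a radial, compactly supported mollifier. Any smooth pair $(m,q)$ with proper support defines a configuration, by Lemma \ref{lemRepresent} and a partition of unity in time. This configuration has
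\begin{equation}\label{eqSmoothConfig}
u=\PP m,\qquad f=\p_tm+\nabla q+\dv Q(u).
\end{equation}

\begin{proof}[Proof (of Theorem \ref{thmDensity})]
Since $v$ is a weak solution,
\[
\varphi_\ell*v(t)=\varphi_\ell*v(0)-\PP\dv\int_0^t\varphi_\ell*Q(v)\quad\text{in }L^2.
\]
Choose $m_0\in C_c^\infty(\RR^3;\RR^3)$ close to $\varphi_\ell*v(0)$ in $L^2$. Choose a symmetric $R\in C_c^\infty([0,T]\x\RR^3)$ close to $Q(v)$ in $C([0,T];L^1)$. Take $q=0$ and
\[
m(t)=m_0-\dv\int_0^t\varphi_\ell*R,\qquad\text{so that}\qquad f=\dv\big(Q(u)-\varphi_\ell*R\big).
\]
If we first take $\ell$ small and then make the two approximations accurate, $\|u-v\|_{L^2}$ and $\|Q(u)-\varphi_\ell*R\|_{L^1}$ become uniformly small. The function $e-\|v\|_{L^2}^2$ has a positive minimum, so by Lemma \ref{lemDefect}.4 the configuration is admissible. Theorem \ref{thmGeneral} gives a solution with
\[
\|\tilde u-v\|_{L^2}\leq2G^{1/2}+\|u-v\|_{L^2}\leq3\left(e-\|v\|_{L^2}^2\right)^{1/2}.\qedhere
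\]
\end{proof}

\subsection{Prescribing the initial velocity}\label{secCauchy}

Suppose that $v\in L^2$ is divergence free, with $\curl v$ supported in a closed ball $B$. Then $v=\nabla\Phi$ outside $B$, for a harmonic function $\Phi$ that we normalise to vanish at a fixed point. Let $\chi\in C_c^\infty(\RR^3)$ equal $1$ near $B$. The field
\begin{equation}\label{eqImpulseDensity}
m=v-\nabla((1-\chi)\Phi)
\end{equation}
is supported in $\supp\chi$, depends continuously on $v$ in $L^2$, and satisfies $\PP m=v$.

\begin{proof}[Proof (of Theorem \ref{thmCauchy})]
\emph{Part 1.} Let $I=(0,\infty)$, and let $m_0$ be given by \eqref{eqImpulseDensity} for $u_0$. We first choose a smooth symmetric matrix field $R$, with proper support, such that as $t\to0$,
\[
\|R(t)-Q(u_0)\|_{L^1}+t\|\p_tR(t)\|_{L^1}+t\|\dv R(t)\|_{L^2}\to0.
\]
To do so, take symmetric $R_n\in C_c^\infty$ converging to $Q(u_0)$ in $L^1$. Take times with $0<t_{n+1}\leq t_n/4$ and $t_n\max_{i\leq n+1}\|\dv R_i\|_{L^2}\leq1/n$. Let $R=R_1$ for $t\geq t_1$ and $R=R_{n+1}$ on $[t_{n+1},t_n/2]$, and interpolate on $[t_n/2,t_n]$ with a rescaled cutoff.

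Now set $q=0$ and $m(t)=\varphi_t*m_0-\dv(tR(t))$. Then $u(t)\to u_0$ in $L^2$ as $t\to0$. Let $\zeta\in C_c^\infty$ be the radial function with $\nabla\zeta=-x\varphi$, and put $\zeta_t=t^{-3}\zeta(\cdot/t)$. Then $\p_t\varphi_t=t\Delta\zeta_t$. Writing $z=t\,\zeta_t*m_0$, we see from \eqref{eqSmoothConfig} that
\[
f=\dv\Big(Q(u)-R-t\p_tR+2\nabla^sz-(\dv z)\,\id\Big).
\]
We have $\|\nabla z\|_{L^1}\to0$, since $m_0\in L^1$ and the kernels $t\nabla\zeta_t$ have mean zero, bounded $L^1$ norm and shrinking support. So the $L^1$ norm $\delta(t)$ of the matrix in brackets is continuous and tends to zero with $t$.

By Lemma \ref{lemDefect}.4, the configuration is admissible for $e(t)=\|u(t)\|_{L^2}^2+\delta(t)/c_0+t$. Its gap tends to zero with $t$. Hence the solution given by Theorem \ref{thmGeneral} converges to $u_0$ in $L^2$ as $t\to0$.

\emph{Part 2.} Apply Theorem \ref{thmFilament} on $[0,2T]$, with any curve at rest, $h\equiv1$ and a strictly decreasing energy. Call the solution $v$, and let $u_0=v(0)$. Let $m(t)$ be given by \eqref{eqImpulseDensity} for $v(t)$, with a fixed ball $B$.

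The distribution $\p_tm+\dv Q(v)$ is curl free. It is supported in a fixed ball, because $\dv Q(v)=0$ where $v$ is irrotational. So it equals $-\nabla q$, for a distribution $q$ supported in that ball. By Lemma \ref{lemDefect}.4, the quantities $\langle m(t),\rho_l\rangle=\langle\curl v(t),\Psi_l\rangle$ are therefore constant. (This argument applies to any weak solution with vorticity in a fixed ball, and shows that \eqref{eqImpulses} is necessary in Theorem \ref{thmFilament}.)

Let $I=(0,T]$, and let $\psi_n\in C_c^\infty(I)$ be a locally finite partition of unity. Let $m_n$, $q_n$ and $R_n$ be mollifications in space and time of $m$, $q$ and $Q(v)$, at a scale depending on $n$ and with a kernel that is even in $x$. The pair $(\sum\psi_nm_n,\sum\psi_nq_n)$ defines a configuration with
\[
f=\sum_n\psi_n'\,(m_n-m)+\dv\Big(Q(u)-\sum_n\psi_nR_n\Big).
\]
Each $m_n-m$ is balanced and supported in a fixed ball. By parts 1 and 4 of Lemma \ref{lemDefect}, we can choose the scales so that $\|u-v\|_{L^2}$ and $\cD(f,\RR^3)$ lie below any given tolerance on $I$.

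Since $\|u_0\|_{L^2}^2-\|v(t)\|_{L^2}^2>0$ on $I$, we can thus make the configuration admissible for the constant $e=\|u_0\|_{L^2}^2$, with $u(t)\to u_0$ and $G(t)\to0$ as $t\to0$. For any dimension profile $h$, Theorem \ref{thmGeneral} now gives the required solution.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof (of Proposition \ref{propSharp})]
Let $p'=p/(p-1)\in(1,2]$, and suppose that $\cH^{3-p'}(Z)<\infty$. Then $Z$ has zero $p'$-capacity \cite[Section 4.7]{EvansGariepy}. So there are $\zeta_n\in C_c^\infty(\RR^3)$, equal to $1$ near $Z$, with $\zeta_n\to0$ in $W^{1,p'}_{\mathrm{loc}}$. For any test field $\phi$,
\[
\langle\curl u,\phi\rangle=\langle\curl u,\zeta_n\phi\rangle=\int u\cdot\curl(\zeta_n\phi)\,\d x\to0.
\]
Hence $u\in L^2$ is both curl free and divergence free, and so $u=0$, a contradiction. The last two claims follow because $3-p'$ equals $1$ for $p=2$ and exceeds $1$ for $p>2$.
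\end{proof}

\begin{thebibliography}{99}
\bibitem{AcostaDuran} G.~Acosta and R.~G.~Dur\'an, \emph{Divergence Operator and Related Inequalities}, Springer, 2017.
\bibitem{BGS} G.~Bouchitt\'e, W.~Gangbo and P.~Seppecher, Michell trusses and lines of principal action, \emph{Math. Models Methods Appl. Sci.} 18 (2008), 1571--1603.
\bibitem{BCK} E.~Bru\`e, M.~Colombo and A.~Kumar, Flexibility of two-dimensional Euler flows with integrable vorticity, arXiv:2408.07934.
\bibitem{BCV} T.~Buckmaster, M.~Colombo and V.~Vicol, Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1, arXiv:1809.00600.
\bibitem{BuckmasterVicol} T.~Buckmaster and V.~Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019), 101--144.
\bibitem{CheskidovLuo} A.~Cheskidov and X.~Luo, Sharp nonuniqueness for the Navier--Stokes equations, arXiv:2009.06596.
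\bibitem{DDMW} J.~D\'avila, M.~del Pino, M.~Musso and J.~Wei, Travelling helices and the vortex filament conjecture in the incompressible Euler equations, \emph{Calc. Var. Partial Differential Equations} 61 (2022).
\bibitem{DeLellisSzekelyhidi} C.~De Lellis and L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009), 1417--1436.
\bibitem{DemmelWiedemann} J.~Demmel and E.~Wiedemann, Existence of vortex sheets without distinguished sign, arXiv:2612.48557.
\bibitem{DeRosaHaffter} L.~De Rosa and S.~Haffter, Dimension of the singular set of wild H\"older solutions of the incompressible Euler equations, arXiv:2102.06085.
\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as and D.~Peralta-Salas, An extension theorem for weak solutions of the 3d incompressible Euler equations and applications to singular flows, arXiv:2404.08115.
\bibitem{EvansGariepy} L.~C.~Evans and R.~F.~Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
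\bibitem{FPR} C.~L.~Fefferman, B.~C.~Pooley and J.~L.~Rodrigo, Non-conservation of dimension in divergence-free solutions of passive and active scalar systems, arXiv:1905.05728.
\bibitem{FlandoliGubinelli} F.~Flandoli and M.~Gubinelli, The Gibbs ensemble of a vortex filament, arXiv:math-ph/0009005.
\bibitem{Fraenkel} L.~E.~Fraenkel, On steady vortex rings of small cross-section in an ideal fluid, \emph{Proc. Roy. Soc. London A} 316 (1970), 29--62.
\bibitem{GHM} F.~Gancedo, A.~Hidalgo-Torn\'e and F.~Mengual, Dissipative Euler flows originating from circular vortex filaments, arXiv:2404.04250.
\bibitem{Gavrilov} A.~V.~Gavrilov, A steady Euler flow with compact support, \emph{Geom. Funct. Anal.} 29 (2019), 190--197.
\bibitem{GrottoPappalettera} F.~Grotto and U.~Pappalettera, Burst of point vortices and non-uniqueness of 2D Euler equations, \emph{Arch. Ration. Mech. Anal.} 245 (2022), 89--125.
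\bibitem{GJZ} D.~Guo, I.-J.~Jeong and L.~Zhao, Global dynamics of a single vortex ring, arXiv:2602.20131.
\bibitem{IsettOh} P.~Isett and S.-J.~Oh, On nonperiodic Euler flows with H\"older regularity, \emph{Arch. Ration. Mech. Anal.} 221 (2016), 725--804.
\bibitem{JerrardSeis} R.~L.~Jerrard and C.~Seis, On the vortex filament conjecture for Euler flows, \emph{Arch. Ration. Mech. Anal.} 224 (2017), 135--172.
\bibitem{Li} S.~Li, Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign, arXiv:2611.39779.
\bibitem{MengualSzekelyhidi} F.~Mengual and L.~Sz\'ekelyhidi Jr., Dissipative Euler flows for vortex sheet initial data without distinguished sign, arXiv:2005.08333.
\bibitem{NguyenWang} Q.-H.~Nguyen and Z.~Wang, Flexibility for the three-dimensional Navier--Stokes equations via moving Hill vortices, arXiv:2608.20068.
\bibitem{Szekelyhidi} L.~Sz\'ekelyhidi Jr., Weak solutions to the incompressible Euler equations with vortex sheet initial data, \emph{C. R. Math. Acad. Sci. Paris} 349 (2011), 1063--1066.
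\end{thebibliography}

\end{document}
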